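\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\mf}{\mathfrak}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Te}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\on}{\operatorname}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\fus}{\circledast}
\newcommand{\Sig}{\Sigma}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\Hp}{H^1_{\rm par}}

\begin{document}

\title[Ergodicity on moduli spaces]{Ergodicity on moduli spaces of flat connections for all compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

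\begin{abstract}
The moduli space of flat $G$-connections on a surface, with prescribed
conjugacy classes on the boundary, is the reduction of a fusion product.
On this space, we prove Goldman's conjecture on the
ergodicity of the mapping class group action for every compact connected
Lie group, every surface of positive genus and every choice of boundary
classes. In genus zero we give a necessary and sufficient condition for
ergodicity, and we verify it whenever four of the classes are regular.
\end{abstract}

\maketitle

\section{Introduction}
This paper treats a problem in ergodic theory on spaces that we describe
by the fusion of quasi-Poisson manifolds, introduced by
Alekseev, Kosmann-Schwarzbach and Meinrenken \cite{akm}. In \cite{akm}, fusion serves to construct the Poisson
structure on the representation variety of a surface group. Here we study
the dynamics of the mapping class group on the leaves of that structure.

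Let $G$ be a compact connected Lie group, $\Sig$ a compact connected
oriented surface of genus $h$ with $r$ boundary circles, and
$\Co_1,\ldots,\Co_r$ conjugacy classes in $G$. The {\em moduli space} $\M$
consists of the conjugacy classes of homomorphisms $\pi_1(\Sig)\to G$ that
take the $j$th boundary loop into $\Co_j$. Each component of $\M$ carries
a finite Liouville measure, which is preserved by the pure mapping class
group $\Gamma$.

Goldman \cite{go:er} conjectured that this action is ergodic, and proved
it for groups that are locally products of copies of $\on{SU}(2)$ and
$\on{U}(1)$. Pickrell and Xia \cite{px1,px2} proved it for $h\ge 2$, and
for almost every boundary class on the one-holed torus. The latter result
gives no information on any prescribed class. Goldman, Lawton and Xia
\cite{glx} treated all classes on the one-holed torus for $G=\on{SU}(3)$.
We know of no published result in genus zero for simple groups of higher
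rank.

Our main result, Theorem \ref{th:positive}, settles the conjecture in
positive genus: {\em for all $G$, all $h\ge 1$ and all boundary classes,
the action on every component of $\M$ is ergodic, and even weakly mixing.}

In genus zero some hypothesis is needed, since $\Gamma$ is trivial for
$r=3$ while $\M$ may have positive dimension. After a reduction to finite
stabilizers, we show that {\em the action is ergodic if and only if class
functions of simple closed curves provide local coordinates at a single
point} (Theorem \ref{th:criterion}). We deduce ergodicity, for all $G$, if
four of the classes are regular. For simple $G$ and finite generic
stabilizer, we also deduce it if at least $5\dim G$ classes are
non-central (Theorem \ref{th:zero}). The remaining cases are covered by
the criterion, but we do not list the exceptions.

The proof of the criterion has three steps. If the action is not ergodic,
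it preserves a semi-algebraic hypersurface. The area of this hypersurface
is a plurisubharmonic function of slow growth on the moduli space of
Riemann surfaces, hence constant. This forces a part of the complex
structure of $\M$ to be independent of the Riemann surface, first along
the hypersurface and then everywhere. In positive genus we verify the
criterion by splitting off one fusion factor and recovering a
representation from its traces on simple closed curves.

Several ingredients come from earlier work. The passage from Dehn twists
to Hamiltonian flows is due to Goldman and Xia \cite{go:er,gx}. Inequality
\eqref{eq:forni} is Forni's variational formula \cite{fo}; for Hodge
theory in the dynamics on character varieties see also \cite{fglm}.
Deducing flatness from subharmonicity is the mechanism of the theorem of
the fixed part, used in Teichm\"uller dynamics by Filip \cite{fi}. The
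quadratic differentials in Lemma \ref{lem:hodge} appear in the work of
Hitchin \cite{hi} and of Landesman and Litt \cite{ll}. Bridgeman, Canary
and Labourie \cite{bcl} used the traces of curves $ba^n$ to recover
Hitchin representations. Corollary \ref{cor:split} is analogous to a
theorem of Boggi, Putman and Salter \cite{bps} on finite covers.

The sections are arranged in the following way. Section \ref{sec:fusion}
describes $\M$ by {\em fusion} and reduces the problem to finite
stabilizers. In Section \ref{sec:twists} we study Dehn twists by means of
{\em cross-sections}. Section \ref{sec:area} concerns the area of an
invariant hypersurface, and Section \ref{sec:criterion} contains the
criterion. It is applied to positive genus in Section \ref{sec:positive}
and to genus zero in Section \ref{sec:zero}. In Appendix A we prove a
lemma on the Hodge filtration.

\vskip.3in
\begin{center}
{\sc Notations}
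\end{center}
\vskip.1in
We fix an invariant inner product on $\g$, written as a dot, and a maximal
torus $T$. In the complexification $G_\C$, let $B^\pm=T_\C U^\pm$ be
opposite Borel subgroups. The simple roots are $\alpha_i$, the fundamental
weights are $\varpi_i$, and
$\alpha(\exp\xi)=e^{2\pi\sqrt{-1}\langle\alpha,\xi\rangle}$. For a dominant
weight $\lambda$, we denote by $V_\lambda$ the irreducible module and by
$\Delta_\lambda(g)$ the diagonal entry of $g$ at the highest weight
vector. An element of $G$ is {\em regular} if its centralizer has
dimension $\dim T$.

We put $\pi=\pi_1(\Sig)$ and assume $r\ge1$. A closed surface is treated
by removing a disc and taking $\Co_1=\{e\}$. The group $\Gamma$ is
generated by the Dehn twists $\tau_\gamma$ along simple closed curves
$\gamma$. For a polynomial class function $f$ on $G$ we set
$f_\gamma(\rho)=f(\rho(\gamma))$. The adjoint local system of $\rho$ is
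$\g_\rho$. A superscript $\om$ denotes the symplectic orthogonal. An
action on $X$ is {\em weakly mixing} if it is ergodic on $X\times X$. For
semi-algebraic sets we refer to \cite{bcr}.

\section{Moduli spaces and fusion}\label{sec:fusion}
Let ${\bf D}(G)$ be the Hamiltonian quasi-Poisson manifold $G\times G$
whose moment map is the commutator. By \cite[Sections 5, 6, 10]{akm},
$\M=\Phi^{-1}(e)/G$ is the reduction of the non-degenerate Hamiltonian
quasi-Poisson manifold
$$ M=\underbrace{{\bf D}(G)\fus\ldots\fus{\bf D}(G)}_{h}\fus\,
\Co_1\fus\ldots\fus\Co_r,\qquad \Phi=\prod_i[a_i,b_i]\prod_j c_j.$$
We shall use three consequences of this description.

First, a moment map is a submersion where the stabilizer is finite
\cite[Section 6]{akm}. Hence, for a splitting $M=M_1\fus M_2$, the
projection $\Phi^{-1}(e)\to M_2$ is a submersion at all points whose
component in $M_1$ has finite stabilizer.

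Secondly, the bivector field of $M$ is polynomial, so that the invariant
polynomials form a Poisson algebra. Their Hamiltonian flows are complete
and equivariant, and they preserve $\Phi$. A set of generators of this
algebra embeds $\M$ in a Euclidean space as a compact semi-algebraic set,
on which $\Gamma$ acts by polynomial maps.

Thirdly, taking the logarithm of $\Phi$ turns a neighborhood of
$\Phi^{-1}(e)$ into an ordinary Hamiltonian manifold
\cite[Section 7]{akm}. By \cite{sl}, each component of $\M$ therefore has
an orbit type stratum $X$ which is open, dense and connected. This {\em
principal stratum} is a semi-algebraic, real analytic symplectic manifold.
If $G$ is simply connected, then $\M$ is connected
\cite[Theorem 7.2]{amm}.

\begin{definition}
The principal stratum $X$ is {\em irreducible} if $G$ is simply connected
and the points of $X$ have finite stabilizers.
\end{definition}

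Let $\Hp$ denote the image of the compactly supported cohomology of the
interior of a surface in $H^1$. It consists of the classes that vanish on
the boundary circles. For an orthogonal local system $V$ without
invariants, with boundary holonomies $c_j$,
\begin{equation}\label{eq:euler}
\dim\Hp(\Sig;V)=(2h-2)\dim V+\sum_j\on{rank}(c_j-1).
\end{equation}
If $X$ is irreducible, its tangent space at $x=[\rho]$ is
$\Hp(\Sig;\g_\rho)$, and its symplectic form $\om$ is the cup product.

\begin{lemma}\label{lem:reduce}
For every principal stratum $X$ there is an irreducible one, $X'$, for a
group $G'$ and classes $\Co'_j$ on the same surface, such that weak mixing
on $X'$ implies weak mixing on $X$. If $\Co_j$ is regular, so is $\Co'_j$.
If the stabilizers on $X$ are finite, then $G'$ is the universal cover of
$G$ and $\Co_j'$ is a lift of $\Co_j$.
\end{lemma}

\begin{proof}
Take $[\rho]\in X$ and a maximal torus $T_0$ of its stabilizer. The
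centralizer $H$ of $T_0$ is connected, has maximal rank, and contains
$\rho(\pi)$. The stabilizer of $\rho$ in $H$ has identity component $T_0$.
Hence $H$ has a finite cover $G'\times T_0$ with $G'$ simply connected.
Since $\pi$ is free, $\rho$ lifts to this cover, and the $G'$-component of
the lift has finite stabilizer. The boundary classes of the lift define a
moduli space $\M'\times Y$, where $Y$ is a torsor under $T_0^{2h}$.

The image of the equivariant map $\M'\times Y\to\M$ is closed. It is also
open in $X$. Indeed, by the slice theorem, a representation close to an
$H$-valued point of $X$ is conjugate to a nearby $H$-valued one. Its
boundary values lie in the same $H$-classes, because $\Co_j\cap H$ is a
finite union of $H$-classes. Thus the image contains $X$, and the
semi-algebraic image of the dense subset $X'\times Y$ contains almost all
of $X$. By Sard's theorem, subsets of $X$ or $X\times X$ of positive
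measure have preimages of positive measure.

Finally, $Y$ is weakly mixing. It is a point if $h=0$, and otherwise a
mapping class that is hyperbolic on the homology of the closed surface
acts on it by a mixing affine map. Products of weakly mixing actions are
weakly mixing.
\end{proof}

From now on $X$ is irreducible, except in the statements of Theorems
\ref{th:positive} and \ref{th:zero}.

\section{Dehn twists and cross-sections}\label{sec:twists}
For a Hamiltonian torus action with moment map $\xi$, the time one flow of
$\frac12|\xi|^2$ is an irrational rotation on almost every orbit. In this
section we check that Dehn twists have this form, even if the holonomy
along the curve is nowhere regular.

A flat connection can be cut along a simple closed curve $\gamma$ and
reglued by any element that commutes with $\rho(\gamma)$. We call this a
{\em twist}. The twist by $\rho(\gamma)$ is $\tau_\gamma$. By Poincar\'e
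duality, the velocity $\gamma\otimes v$ of the twists by $\exp(tv)$
satisfies
\begin{equation}\label{eq:dual}
\om(\gamma\otimes v,u)=v\cdot u(\gamma)
\end{equation}
for all tangent cocycles $u$, with suitable orientations. In particular
the flow of $f_\gamma$ consists of the twists by
$\exp(t\nabla f(\rho(\gamma)))$, see \cite{go:in}. Let $X_\gamma\subset X$
be the open subset of full measure on which the centralizer of
$\rho(\gamma)$ has minimal dimension.

\begin{proposition}\label{prop:torus}
Each component of $X_\gamma$ carries a semi-algebraic Hamiltonian action
of a torus $A$, such that the orbit through any point is the union of the
flow lines of the functions $f_\gamma$ through that point. One has
$\tau_\gamma x=t(x).x$, where $t(x)\in A$ depends only on the class of
$\rho(\gamma)$ and generates a dense subgroup for almost all $x$.
\end{proposition}

\begin{proof}
On the component, $\rho(\gamma)$ is conjugate to $\exp\xi(x)$, where
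$\xi(x)$ lies in a fixed open face $\sigma$ of the alcove. We pass to the
cross-section $\rho(\gamma)\in\exp\sigma$, as in \cite[Section 8]{akm}.
Its structure group is the centralizer $H$ of $\exp\sigma$, which is
connected. The face $\sigma$ is parallel to the center $\mf z$ of $\h$,
and the gradients $\nabla f(\exp\xi)$ fill out $\mf z$. Hence the twists
by the torus $\exp\mf z$ define an action with the stated orbits. It is
semi-algebraic because $\exp\sigma$ is a semi-algebraic set.

For $v\in\h$, the right-hand side of \eqref{eq:dual} equals
$v\cdot d\xi(u)$. Thus the moment map of the action is the projection
$\xi'$ of $\xi$ to $\mf z$. Moreover, the twists by $[H,H]$ have zero
velocity, and so they fix $x$. It follows that $\tau_\gamma x=\exp(\xi').x$.

Let $A$ be the quotient of $\exp\mf z$ by the kernel of the action. Almost
everywhere, the image of $d\xi'$ is the orthogonal complement of the Lie
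algebra of this kernel. Hence the map $x\mapsto t(x)\in A$ is a submersion
almost everywhere, which proves the last assertion.
\end{proof}

Let $\D_x\subset T_xX$ be the span of the Hamiltonian vector fields of all
$f_\gamma$. Then $\D^\om$ is the common kernel of the $df_\gamma$. Let
$X_*$ be the dense open set where $\D$ has maximal rank. Its complement is
$\Gamma$-invariant. It is cut out by polynomials, namely by minors of the
matrix of brackets of the $f_\gamma$ with the coordinate functions.

\begin{lemma}\label{lem:inv}
For almost all $x$, all $u\in\D_x^\om$ and all $t$ in one of the tori $A$,
one has $t_*u\in\D^\om$. Consequently $\D$ is integrable on $X_*$.
\end{lemma}

\begin{proof}
Since $d\xi(u)=0$, we have $(t(x)^n)_*u=(\tau_\gamma^n)_*u\in\D^\om$ for
all $n$, and the powers of $t(x)$ are dense in $A$. Thus the vector fields
generating the tori preserve $\D^\om$ and $\D$ on $X_*$. They span $\D$
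almost everywhere.
\end{proof}

By an {\em invariant hypersurface} we mean a closed, $\Gamma$-invariant,
semi-algebraic subset of $X$ of codimension one.

\begin{proposition}\label{prop:hyper}
{\rm (a)} If $\D_x=T_xX$ for some $x$, and if there is no invariant
hypersurface, then the action on $X$ is ergodic.

{\rm (b)} For almost all $x$, every hyperplane of $T_xX$ containing $\D_x$
is tangent to an analytic hypersurface $N_0\ni x$ which is contained in an
invariant hypersurface.
\end{proposition}

\begin{proof}
(a) By Proposition \ref{prop:torus}, a bounded measurable invariant
function is invariant under the flows of the $f_\gamma$. It is therefore
locally constant on $X_*$, up to a null set. The complement of $X_*$ has
codimension at least two, so $X_*$ is connected.

(b) Let $x$ lie in $X_*$ and in all $X_\gamma$. Choose circle subgroups of
the tori whose generators form a basis of $\D_x$. Choose a semi-algebraic
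analytic submanifold through $x$, tangent to a complement of $\D_x$ in the
given hyperplane. Moving it successively by small elements of the circles,
we obtain a connected semi-algebraic analytic hypersurface $N_0$, tangent
to $\D$ by Lemma \ref{lem:inv}.

The Zariski closure $N$ of $N_0$ in $X$ has codimension one. Its ideal is
stable under the derivations $\{f_\gamma,\cdot\}$, so $N$ is preserved by
their flows. Hence $\tau_\gamma^{\pm1}(N_0\cap X_\gamma)\subset N$. By
analyticity $N_0\cap X_\gamma$ is dense in $N_0$, and therefore
$\tau_\gamma^{\pm1}N\subset N$.
\end{proof}

\section{The area of an invariant hypersurface}\label{sec:area}
A conformal structure on the surface determines a complex structure and a
metric on $X$. The volume of this metric is the Liouville measure, but the
area of a hypersurface varies in general. We will show that it cannot vary
if the hypersurface is invariant.

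Collapse the boundary circles to marked points $p_j$ on a closed surface
$\bar\Sig$, and let $\Te$ be the Teichm\"uller space. We may assume
$2h-2+r>0$, since otherwise $X$ is a point. For $x=[\rho]$ and $z\in\Te$,
let $L_{x,z}\subset T_xX\otimes\C$ be the space of classes of
square-integrable holomorphic $1$-forms on the punctured surface, with
values in $\g_\rho\otimes\C$.

Near any $x_0\in X$, an analytic family of representatives extends to a
holomorphic family of homomorphisms $\pi\to G_\C$, parametrized by a small
complexification $X_\C$. The boundary values remain conjugate to elements
of $G$, so $L_{x,z}\subset T_xX_\C$ is defined for $x\in X_\C$ as well.
The following lemma is proved in Appendix A.

\begin{lemma}\label{lem:hodge}
Near any point $(x_0,z_0)\in X\times\Te$, the spaces $L_{x,z}$ form a
holomorphic bundle of Lagrangian subspaces over $X_\C\times\Te$, with the
following properties.

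{\rm (a)} If $\varphi$ is a holomorphic section and $\psi\in L_{x,z}$,
then the derivative in the direction of a Beltrami differential $\mu$
satisfies $\om(\p_\mu\varphi,\psi)=\int\mu\,(\varphi\cdot\psi)$, up to a
non-zero constant. Here $\varphi\cdot\psi$ is an integrable holomorphic
quadratic differential.

{\rm (b)} For fixed $z$, the distribution $L_{\cdot,z}$ is integrable and
its leaves have complex affine structures. If a holomorphic function
$q(x,z)$ is constant on the leaves, then its derivatives $\p_zq$ are
affine on the leaves.
\end{lemma}

For $x\in X$, positivity gives
$T_xX\otimes\C=L_{x,z}\oplus\overline{L}_{x,z}$. We write
$u=u_z^{1,0}+\overline{u_z^{1,0}}$ for $u\in T_xX$. Let $\|u\|_z$ be the
$L^2$-norm of the corresponding harmonic form. By Stokes' theorem and a
cut-off at the punctures, it is the infimum of the norms of the closed,
compactly supported representatives of $u$. These norms define a metric on
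$X$ which is compatible with $\om$. We call
$$ F_x=\bigcap_{z\in\Te}L_{x,z}$$
the {\em fixed part} at $x$.

\begin{lemma}\label{lem:est}
{\rm (a)} One has $\|u\|_{z'}\le e^{\on{dist}(z,z')}\|u\|_z$ for the
Teichm\"uller distance.

{\rm (b)} Fix $z$ and a Riemannian metric on $M$. There is a constant $C$,
independent of $x$, such that $\|u\|_z\le C|\tilde u|$ for every vector
$\tilde u$ tangent to $\Phi^{-1}(e)$ that projects to $u$.

{\rm (c)} One has $F_x\subset\D_x^\om\otimes\C$.
\end{lemma}

\begin{proof}
(a) A quasiconformal map changes the squared norm of a $1$-form by a
factor at most equal to its dilatation.

(b) The cocycle $\tilde u$ defines a flat affine bundle modeled on
$\g_\rho$. Fix a finite cover of the surface by discs and punctured discs.
On each of them the affine bundle has a flat section, and these can be
chosen with differences bounded by a constant times $|\tilde u|$. At the
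punctures this uses that the non-zero eigenvalues of $1-\Ad_{c_j}$ do not
depend on $x$. Patch the sections by a fixed partition of unity. The
derivative of the result is a compactly supported representative of $u$
with the required bound.

(c) Choose $z$ so that $\gamma$ is the core of an annulus of modulus $R$.
The vector $v=\nabla f(\rho(\gamma))$ is a parallel section on the
annulus. If $\eta$ represents $u$, then $df_\gamma(u)$ is the period of
$v\cdot\eta$, up to sign. The Cauchy--Schwarz inequality gives
$|df_\gamma(u)|^2\le|v|^2\|u\|_z^2/R$. If $u=\varphi+\bar\varphi$ with
$\varphi\in F_x$, then $\|u\|_z^2=2|\om(\varphi,\bar\varphi)|$ is
independent of $z$. Now let $R\to\infty$.
\end{proof}

\begin{proposition}\label{prop:area}
Let $N$ be an invariant hypersurface, and $N^\circ$ the set of points near
which it is an analytic submanifold of codimension one. For $x\in N^\circ$
and $u\in(T_xN)^\om$, the component $u_z^{1,0}$ is independent of $z$.
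\end{proposition}

\begin{proof}
We first compute the variation of the norm of any $u\ne0$ along a
holomorphic disc in $\Te$, with coordinate $z$. Choose a unitary basis of
$L_{x,0}$ and the conjugate basis of $\overline{L}_{x,0}$. Then $L_{x,z}$
is the graph of a symmetric matrix $Z=Z(z)$, holomorphic in $z$, with
$Z(0)=0$. Write $u=(\varphi,\bar\varphi)$, scaled so that $|\varphi|=1$.
Then $u_z^{1,0}=(w,Zw)$, where $w+\bar Z\bar w=\varphi$. Hence
\begin{equation}\label{eq:w}
w=\varphi-\bar Z\bar\varphi+\bar ZZ\varphi+O(|z|^3),
\end{equation}
$$ \tfrac12\|u\|_z^2=|w|^2-|Zw|^2
=1-2\on{Re}(\varphi^tZ\varphi)+2|Z\varphi|^2+O(|z|^3).$$
With $Z'=Z'(0)$, we obtain at $z=0$
\begin{equation}\label{eq:forni}
\p_z\p_{\bar z}\log\|u\|_z^2=2|Z'\varphi|^2-|\varphi^tZ'\varphi|^2
\ge|Z'\varphi|^2 .
\end{equation}
Thus $\log\|u\|_z$ is plurisubharmonic on $\Te$.

Fix $z_0$, and let $\nu$ be the area measure of $N^\circ$ for the metric
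$\|\cdot\|_{z_0}$. It is finite. Indeed, the map $\Phi^{-1}(e)\to\M$ has a
semi-algebraic section over $N$. Its image is a bounded semi-algebraic set
of dimension $\dim N$, which has finite area by the Crofton formula, and
Lemma \ref{lem:est}(b) applies.

Let $\pm u(x)$ span $(T_xN)^\om$, with $\|u\|_{z_0}=1$. The conormal
$\om(u,\cdot)$ has length $\|u\|_z$, and the volume form of $X$ does not
depend on $z$. Therefore the area of $N^\circ$ is
$$ \on{Ar}(z)=\int_{N^\circ}\|u(x)\|_z\,d\nu(x).$$
This function is $\Gamma$-invariant. Its logarithm is plurisubharmonic,
since this property passes to integrals, and it is Lipschitz by Lemma
\ref{lem:est}(a).

The quotient of $\Te$ by a suitable subgroup of finite index in $\Gamma$
is a smooth quasi-projective variety, and any two of its points lie on an
irreducible algebraic curve. On the normalization of this curve,
$\log\on{Ar}$ is subharmonic. By Royden's theorem the Teichm\"uller metric
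is the Kobayashi metric \cite{ga}. Hence
$\log\on{Ar}=O(\log\log|\zeta|^{-1})$ in a coordinate $\zeta$ at a puncture
of the curve. So $\log\on{Ar}$ extends subharmonically to the compact
curve. We conclude that $\on{Ar}$ is constant.

The mean value inequalities for the functions $z\mapsto\|u(x)\|_z$ thus
integrate to equalities. By continuity in $x$, each of these functions is
pluriharmonic. Its logarithm is then plurisuperharmonic, and
\eqref{eq:forni} gives $Z'\varphi=0$ for every disc. By \eqref{eq:w}, all
first derivatives of $u_z^{1,0}$ vanish.
\end{proof}

\section{A criterion for ergodicity}\label{sec:criterion}
A real analytic condition may hold on a hypersurface and nowhere else,
whereas a holomorphic condition that holds on a real hypersurface holds
identically. We use the complexification to pass from the first situation
to the second.

\begin{proposition}\label{prop:spread}
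If $X$ contains an invariant hypersurface, then $F_x\ne0$ for all $x\in X$.
\end{proposition}

\begin{proof}
We work near a point of $N^\circ\times\Te$, with an analytic defining
function $s$ for $N^\circ$. Let $2n=\dim X$. By Lemma \ref{lem:hodge},
there is a holomorphic map $q:X_\C\times\Te\to\C^n$ such that each
$q(\cdot,z)$ is a submersion whose fibers are the leaves of $L_{\cdot,z}$.
Since $L_{x,z}$ is a real complement of $T_xX$, we may assume that each
leaf is connected and meets $X$ in one point. Extend $s$ to a real
function that is constant on the leaves,
$$ \tilde s(x,z)=\sigma(q(x,z),z),\qquad
\tilde s(x,z)=s(x)\ \mbox{ for }x\in X.$$
Since $q$ is holomorphic,
$\p_z\tilde s=\p_z\sigma+\sum_i(\p\sigma/\p q_i)\,\p_zq_i$. By Lemma
\ref{lem:hodge}(b), this function is complex affine on each leaf. It
vanishes at the real point $x$ of the leaf.

At that point, the $(1,0)$-differential $\p_x\tilde s$ vanishes on
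$L_{x,z}$, and twice its real part restricts to $ds$ on $T_xX$. Writing
$ds=\om(u,\cdot)$, it follows that $\p_x\tilde s=\om(u_z^{1,0},\cdot)$. If
$x\in N^\circ$, this is independent of $z$ by Proposition
\ref{prop:area}, so $\p_x\p_z\tilde s=0$. The affine function therefore
vanishes on the entire leaf.

We have shown that $\p_z\tilde s$, and hence $\p_{\bar z}\tilde s$,
vanishes on $\{\tilde s=0\}$. This set is therefore locally a product
$N'\times\Te$, where $N'\subset X_\C$ is a real hypersurface tangent to
all the distributions $L_{\cdot,z}$. So the spaces
$L_{x,z_1},\ldots,L_{x,z_k}$ never span the tangent space if $x\in N'$ and
the $z_i$ are near the base point. This condition is the vanishing of
holomorphic minors. Hence it holds for all $x\in X_\C$, and by analytic
continuation for all $x\in X$ and all $z_i\in\Te$. The spaces $L_{x,z}$
being Lagrangian, $F_x=(\sum_zL_{x,z})^\om$ is non-zero.
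\end{proof}

\begin{theorem}\label{th:criterion}
For an irreducible principal stratum $X$, the following are equivalent.
\begin{enumerate}
\item[(a)] The action of $\Gamma$ is ergodic.
\item[(b)] The differentials $df_\gamma$ span $T_x^*X$ for some $x\in X$.
\item[(c)] The fixed part $F_x$ vanishes for some $x\in X$.
\item[(d)] The action of $\Gamma$ is weakly mixing.
\end{enumerate}
\end{theorem}

\begin{proof}
If (b) fails, Proposition \ref{prop:hyper}(b) shows that almost no orbit
is dense, so (a) fails. Lemma \ref{lem:est}(c) shows that (b) implies (c).
If (c) holds, there is no invariant hypersurface by Proposition
\ref{prop:spread}. Proposition \ref{prop:hyper} then gives first (b) and
then (a). Finally, (b) passes to products of groups. Applied to
$G\times G$, it yields (d).
\end{proof}

The same arguments describe the non-ergodic case.

\begin{corollary}\label{cor:split}
For almost all $x$ one has $\D_x^\om\otimes\C=F_x\oplus\overline{F}_x$.
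Hence, near almost every point, $X$ is a product of two symplectic
manifolds, tangent to $\D$ and to $\D^\om$.
\end{corollary}

\begin{proof}
One inclusion is Lemma \ref{lem:est}(c). For $0\ne u\in\D_x^\om$, apply
Proposition \ref{prop:hyper}(b) to the hyperplane $u^\om$. The conclusion
of Proposition \ref{prop:area} holds on a dense subset of $N_0$, hence at
$x$. This gives the other inclusion. The two distributions are thus
complementary and $\om$-orthogonal, and both are integrable.
\end{proof}

\section{Surfaces of positive genus}\label{sec:positive}
For $\on{SU}(2)$ and for $\on{SU}(3)$ on the one-holed torus, condition
(b) follows from explicit generators of the ring of invariants
\cite{gx,glx}. For a general group we shall instead recover a
representation from the functions $f_\gamma$, up to finitely many choices.
Until Theorem \ref{th:positive} we assume that $G$ is simple, $h\ge1$ and
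$\dim X>0$.

An embedded one-holed torus gives a splitting $M={\bf D}(G)\fus M'$. We
write $\rho=(a,b,m)$, and we use the same letters for loops and for their
holonomies. Put
$$ a'=bab^{-1},\qquad c=a(a')^{-1}.$$
The moment map condition expresses $c$ in terms of $m$. Cutting along $a$
produces a surface $\Sig'$ of genus $h-1$, and $\rho$ restricts to
$\rho'=(a,a',m)$.

\begin{lemma}\label{lem:finite}
For almost all $[\rho]\in X$, the element $a$ is regular and $\rho'$ has
finite stabilizer.
\end{lemma}

\begin{proof}
A lift $\dot w$ of a Coxeter element is regular \cite{ko}, and every
element of $T$ is a commutator $[\dot w,t]$ with $t\in T$ \cite{goto}.
Keeping $m$ fixed, we may therefore replace $(a,b)$ by a pair with $a$
regular. Since $X$ is dense in $\M$, the first assertion follows by
analyticity.

We may assume that the orbit type of $\rho'$ is constant near $\rho$. Let
$S$ be the identity component of its stabilizer, and
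$\mf n=(\g^S)^\perp$. Then tangent vectors of $X$ have zero component in
$H^1(\Sig';\mf n)$. But every class in $\Hp(\Sig';\mf n)$ extends to
$\Sig$, since it has a compactly supported representative. Hence
$\Hp(\Sig';\mf n)=0$.

The maximal tori containing $a$ and $a'$ both contain $S$, so $a$ and $a'$
have no fixed vectors in $\mf n$. Equation \eqref{eq:euler} for $\Sig'$
gives
$$ 0=(2h-2)\dim\mf n+\sum_{j=1}^r\on{rank}(c_j-1|\,\mf n).$$
Suppose $\mf n\ne0$. Then $h=1$, and all $c_j$ act trivially on $\mf n$.
The subalgebra generated by $\mf n$ is an ideal, so all $c_j$ are central.
By \eqref{eq:euler} this means $\dim X=0$, which we have excluded. Hence
$\mf n=0$ and $S$ is trivial.
\end{proof}

\begin{lemma}\label{lem:opposite}
For almost all $[\rho]\in X$, every Borel subgroup $B_1$ containing $a$ is
opposite to every Borel subgroup $B_2$ containing $a'$.
\end{lemma}

\begin{proof}
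The subgroups $B_1,B_2$ vary analytically with $\rho$, and we may assume
that their relative position is locally constant. Let $U$ be the
intersection of their unipotent radicals. We must show that $U$ is
trivial.

For $n\in U$, the triple $(an,a'n,m)$ is a representation of
$\pi_1(\Sig')$ with the same boundary classes as $\rho'$. It is obtained
by regluing along the arc joining the two new boundary circles. Let
$u_v\in\Hp(\Sig';\g_\C)$ be its velocity in the direction $v\in\mf u$. Any
$u\in\Hp(\Sig';\g)$ moves $a$ and $a'$ by infinitesimal conjugations
$\zeta_1$ and $\zeta_2$. Poincar\'e duality gives, as in \eqref{eq:dual},
$$ \om(u_v,u)=\pm\, v\cdot(\zeta_1-\zeta_2).$$
Since $u$ extends to a tangent vector of $X$, it preserves the relative
position. That is, $\zeta_1-\zeta_2\in\mf b_1+\mf b_2=\mf u^\perp$. Hence
$u_v=0$. So there is $\zeta\in\g_\C$, fixed by $m$, with
$$ \Ad_a^{-1}\zeta-\zeta=v=\Ad_{a'}^{-1}\zeta-\zeta.$$
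As $a$ and $a'$ are regular, $\zeta\in\mf b_1\cap\mf b_2$.

Let $Q$ be the group of elements of $B_1\cap B_2$ that centralize $m$ and
preserve $aU$ under conjugation. Since $B_1\cap B_2$ normalizes $U$, the
elements $\zeta$ lie in the Lie algebra of $Q$. Thus the $Q$-orbit of $a$
is dense in $aU$. The $G_\C$-orbit of the $G$-valued representation
$\rho'$ is closed, so it contains all the triples $(an,a'n,m)$. By Lemma
\ref{lem:finite}, they all have finite stabilizers.

An algebraic torus acting on the affine space $aU$ has a fixed point.
Hence $Q$ contains no non-trivial torus, and its identity component lies
in $U$. By dimension it equals $U$. Therefore $m$ centralizes $U$ and $a$
normalizes it, so that the image of $\rho'$ normalizes $U$. If $U$ were
non-trivial, this image would lie in a proper parabolic subgroup $P$, by
the Borel--Tits theorem. But $P\cap G$ has a center of positive dimension,
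contradicting Lemma \ref{lem:finite}.
\end{proof}

The representations lying over $X$ are Zariski dense in an irreducible
complex variety $\mathcal R\subset\on{Hom}(\pi,G_\C)$. We consider
algebraic functions on $\mathcal R$, choosing branches near a general
point.

\begin{definition}
An algebraic function on $\mathcal R$ is {\em spectral} if its
differential at a general point lies in the span of the $df_\gamma$.
\end{definition}

The spectral functions form an algebraically closed field. We call a
matrix, a group element or a polynomial spectral if its entries or
coefficients are. A Borel subgroup containing a regular semisimple
holonomy identifies its centralizer with $T_\C$. By Lemma \ref{lem:inv}
and Zariski density, {\em the twist along $a$ or $b$ by a constant element
of $T_\C$ takes spectral functions to spectral functions.}

Choose a Borel subgroup $B_1\ni a$, let $B_1^{op}\ni a$ be the opposite
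one, and put $B_2=bB_1^{op}b^{-1}$. By Lemma \ref{lem:opposite} we can
conjugate $\rho$ so that $B_1=B^-$ and $B_2=B^+$. Then there are unique
$g^\pm\in U^\pm$ and $\bar a,\bar b\in T_\C$ with
\begin{equation}\label{eq:form}
a=(g^-)^{-1}\bar a\,g^-,\qquad b=g^+\bar b\,g^-,\qquad
a'=g^+\bar a\,(g^+)^{-1}.
\end{equation}
In particular $a=n^-\bar a$, $a'=(n^+)^{-1}\bar a$ and $c=n^-n^+$, with
$n^\pm\in U^\pm$.

The weight vectors $e_1,e_2\in V_{\varpi_i}$ of weights $\varpi_i$ and
$\varpi_i-\alpha_i$ span the standard module of the root subgroup
$\on{SL}_2^{(i)}$. Let $[k]_i$ denote the corresponding $2\times2$
diagonal block of $k\in G_\C$. Define $\kappa_i^\pm$ by
$$ [c]_i=\begin{pmatrix}1&0\\ \kappa_i^-&1\end{pmatrix}
\begin{pmatrix}1&\kappa_i^+\\0&1\end{pmatrix},\qquad
\kappa_i=\kappa_i^+\kappa_i^-.$$
Besides $e_2$ and $e_1$, the blocks $[a]_i$ and $[a']_i$ have the
respective eigenvectors
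\begin{equation}\label{eq:eigen}
p_1(y)=(y-1,\ y\kappa_i^-),\qquad p_2(y)=(\kappa_i^+,\ y-1),
\end{equation}
where $y=\alpha_i(\bar a)$. They determine the Borel subgroups
$B_1'\ni a$ and $B_2'\ni a'$ adjacent to $B_1$ and $B_2$ across the $i$th
wall. By Lemma \ref{lem:opposite}, $\kappa_i^+$, $\kappa_i^-$ and
$\delta=\det(p_2,p_1)$ are non-zero. The pair $(B_1',B_2')$ is the one
obtained by starting from $B_1'$ in place of $B_1$. It is the conjugate of
$(B^-,B^+)$ by the element $g(y)\in\on{SL}_2^{(i)}$ with columns $p_2$ and
$p_1/\delta$.

Using the remaining conjugation by $T_\C$, we arrange that all
$\kappa_i^+=1$. The result is the {\em normal form} of $\rho$ with respect
to $B_1$. Its entries are invariant algebraic functions on $\mathcal R$.

Call a loop $k$ {\em admissible} if $c=kk'$, where $k$ and $k'$ are the
boundary loops of an embedded two-holed torus containing the given
one-holed torus. The identity $[a,kb]=(aka^{-1})(kk'k^{-1})$ shows that
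$a$ and $kb$ then generate another one-holed torus. Together with $a$ and
$b$, the admissible loops generate $\pi$. Indeed, $c$ is a product of
boundary loops and of commutators $[p,q]$, and the initial segments of
this product are admissible, even if we break a commutator after $p$ or
before $q^{-1}$.

\begin{lemma}\label{lem:minors}
The functions $\bar a$, $\bar b$, $\kappa_i$, and $\Delta_\lambda(k)$ for
admissible $k$, are spectral.
\end{lemma}

\begin{proof}
For $\bar a$ this is clear. Let $k$ be admissible or trivial. Twisting the
simple curve $kb$ along $a$, we see that
$\on{tr}_{V_\lambda}(g^-kg^+\bar b\,t)$ is spectral for every constant
$t\in T_\C$. Hence so are its coefficients as a Laurent polynomial in $t$.
The coefficient of $t^\lambda$ is $\Delta_\lambda(k)\,\bar b^\lambda$. For
trivial $k$ and $\lambda=\varpi_i$, the coefficient of
$t^{\varpi_i-\alpha_i}$ is
$\big(1-y\kappa_i/(y-1)^2\big)\,\bar b^{\varpi_i-\alpha_i}$.
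\end{proof}

\begin{lemma}\label{lem:shear}
Suppose that a spectral function depends only on $(a,a',m,B_1,B_2)$. It
remains spectral if $\bar a$ is replaced by $\bar as$, for a constant
$s\in T_\C$ near $e$, while $n^\pm$ and $m$ are kept fixed.
\end{lemma}

\begin{proof}
Twist along $a$ by $t$, which replaces $b$ by $b_t=g^+\bar b\,t\,g^-$.
Then twist along $b$ by $s$. This replaces $(a,a',m)$ by $(as_t,a's_t,m)$,
where $s_t$ corresponds to $s$ in the centralizer of $b_t$. Our function,
composed with these two twists, is spectral.

Now let all $|\alpha_i(t)|\to\infty$. By the contraction principle, $b_t$
has an attracting and a repelling fixed point on the flag variety, and
they converge to $B^+$ and $B^-$ respectively, locally uniformly in
$\rho$. Using the attracting one to define $s_t$, we get $s_t\to s$.
Locally uniform convergence of holomorphic functions implies convergence
of their differentials. So the limit is spectral.
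\end{proof}

\begin{proposition}\label{prop:spectral}
The normal form of $\rho$ is spectral.
\end{proposition}

\begin{proof}
We first treat $a$ and $b$. Since $\kappa_i^+=1$, Lemma \ref{lem:minors}
shows that $[c]_i$, $p_1$, $p_2$, $\delta$ and $g=g(y)$ are spectral. We
claim that $\kappa_j^+(g^{-1}cg)$ is spectral for all $j$. For $j=i$ this
follows from $[g^{-1}cg]_i=g^{-1}[c]_ig$.

Let $j\ne i$, and put $l=-\langle\alpha_j,\alpha_i^\vee\rangle$. In
$V_{\varpi_j}$, the group $\on{SL}_2^{(i)}$ fixes the vector of weight
$\varpi_j$, and the vector of weight $\varpi_j-\alpha_j$ is a highest
weight vector of weight $l$. Using this and the dual statement, we find
$$ \kappa_j^+(g^{-1}cg)=\Psi^+(p_2),\qquad
\kappa_j^-(g^{-1}cg)=\delta^{-l}\,\Psi^-(p_1).$$
Here $\Psi^\pm$ are binary forms of degree $l$ whose coefficients are
entries of $c$, with $\Psi^+(e_1)=1$ and $\Psi^-(e_2)=\kappa_j^-$.

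By Lemma \ref{lem:minors} for the Borel subgroup $B_1'$, the product of
these two functions is spectral. By Lemma \ref{lem:shear}, it remains so
if $y$ is multiplied by any constant near $1$. By interpolation, the
polynomial
$$ \Psi^+(p_2(Y))\;\Psi^-(p_1(Y))$$
in an indeterminate $Y$ is spectral. At $Y=1$ its first factor equals $1$,
and its second factor equals $(\kappa_i^-)^l\kappa_j^-\ne0$. The roots of
a non-zero spectral polynomial are spectral. Hence the first factor is
spectral, which proves the claim.

Thus the normal forms for $B_1$ and for an adjacent Borel subgroup differ
by conjugation by a spectral element. Along a gallery, the same follows
for $B_1$ and $B_1^{op}$. In the normal form for $B_1$, the pair attached
to $B_1^{op}$ is $\big((g^-)^{-1}B^+g^-,\ g^+B^-(g^+)^{-1}\big)$, and this
pair is therefore spectral. Hence $g^\pm$ are spectral, and so are $a$ and
$b$ by \eqref{eq:form}.

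Now let $k$ be admissible. By Lemma \ref{lem:minors} for $B_1'$, the
function
$$\Delta_{\varpi_i}(g^{-1}kg)=\delta^{-1}\det([k]_ip_2,p_1)$$
is spectral. As before, Lemma \ref{lem:shear} shows that the polynomial
$\det([k]_ip_2(Y),p_1(Y))$ is spectral. By \eqref{eq:eigen},
$$ p_1(Y)=R\,p_2(Y),\qquad
R=\begin{pmatrix}0&1\\ \kappa_i&\kappa_i\end{pmatrix}.$$
So this polynomial determines the traceless part of $R^{-1}[k]_i$, which
is therefore spectral. The Gauss decomposition gives
$\det[k]_i=\Delta_{2\varpi_i-\alpha_i}(k)$, which is also spectral. The
traceless part and the determinant fix the square of the trace. Hence
$[k]_i$ is spectral.

Finally, conjugation by $g^-$ takes the pair $(a,kb)$ to $(\bar a,\beta)$,
where $\beta=g^-kg^+\bar b$. The blocks
$[\beta]_i=[g^-]_i[k]_i[g^+\bar b]_i$ are spectral. Apply the first part of
the proof to the one-holed torus generated by $a$ and $kb$. It shows that
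$t\beta t^{-1}$ is spectral for some $T_\C$-valued algebraic function $t$.
By Lemma \ref{lem:opposite} for that torus, the off-diagonal entries of
$[\beta]_i$ are non-zero. Comparing them with those of
$[t\beta t^{-1}]_i$, we see that all $\alpha_i(t)$ are spectral. Hence
$\beta$ and $k$ are spectral.
\end{proof}

\begin{theorem}\label{th:positive}
Let $G$ be a compact connected Lie group, and let $\Sig$ have genus
$h\ge1$. For every choice of boundary classes, the action of $\Gamma$ on
every component of $\M$ is weakly mixing, and in particular ergodic.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:reduce} we may assume that $X$ is irreducible. Condition
(b) of Theorem \ref{th:criterion} can be checked on each simple factor of
$G$, and it is trivial if $\dim X=0$. Otherwise, Proposition
\ref{prop:spectral} shows that at a general point the common kernel of the
$df_\gamma$ is tangent to the conjugation orbit. This is condition (b).
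\end{proof}

\section{Surfaces of genus zero}\label{sec:zero}
A flat connection on a punctured Riemann surface has an underlying
holomorphic bundle, with a parahoric structure at the punctures. In genus
zero we verify condition (c) by degenerating this bundle to one with
structure group $T_\C$.

\begin{proposition}\label{prop:ceil}
Let $h=0$. Suppose that there are $\xi_j\in\mf t$ with $\exp\xi_j\in\Co_j$
such that
\begin{equation}\label{eq:ceil}
\sum_j\lceil\langle\alpha,\xi_j\rangle\rceil\ge2\quad
\mbox{ for every root }\alpha.
\end{equation}
Then $F_x=0$ for some $x\in X$.
\end{proposition}

\begin{proof}
Fix $z\in\Te$, and let $K$ be the canonical bundle of $\bar\Sig$. By Lemma
\ref{lem:hodge}(a), $F_x$ lies in the kernel of the pairing
$(\varphi,\psi)\mapsto\varphi\cdot\psi$ on $L_{x,z}$. We show that this
kernel vanishes for some $x\in X_\C$. It then vanishes for some real $x$
as well.

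Let $\mathcal G$ be the Bruhat--Tits group scheme on $\bar\Sig$ with
generic fiber $G_\C$ and with the parahoric subgroup of $\xi_j$ at $p_j$.
The stack of $\mathcal G$-torsors is smooth, and it is connected because
$G$ is simply connected \cite{he}. Each $x\in X_\C$ defines such a torsor,
by the usual extension across the punctures with the factors $w^{\xi_j}$
in local coordinates $w$ (cf.\ \cite{bs}). Its adjoint bundle is the
bundle $\V$ of Appendix A, and $L_{x,z}=H^0(\V^*\otimes K)$. By
\eqref{eq:seq}, the Kodaira--Spencer map $T_xX_\C\to H^1(\V)$ is
surjective. Hence this family meets every non-empty Zariski open substack.
It suffices to find one torsor for which $H^0(\V)=0$ and the pairing on
$H^0(\V^*\otimes K)$ has zero kernel, since these conditions together are
open.

The trivial torsor has the adjoint bundle
$$ \V_0=(\mf t_\C\otimes\mathcal O)\oplus\bigoplus_\alpha
\mathcal O\Big(\sum_j\lfloor\langle\alpha,\xi_j\rangle\rfloor\,p_j\Big).$$
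By \eqref{eq:ceil}, $H^0(\V_0)=\mf t_\C$ and
$H^0(\V_0^*\otimes K)=\bigoplus_\alpha H_\alpha$, where every
$$H_\alpha=H^0\Big(K\big(\textstyle\sum_j
\lceil\langle\alpha,\xi_j\rangle\rceil\,p_j\big)\Big)$$
is non-zero. Choose $v$ in the dual space $H^1(\V_0)$ with non-zero
components exactly at the roots $\pm\alpha_i$. By smoothness, $v$ is
tangent to a curve of torsors $\V_s$. The first order obstruction to
extending a section of $\V_0^*\otimes K$ is the map
$$ H^0(\V_0^*\otimes K)\to H^1(\V_0^*\otimes K)=\mf t_\C^*$$
dual to $\xi\mapsto[\xi,v]$, and this map is surjective. Hence
$H^0(\V_s)=0$ for small $s\ne0$, and $H^0(\V_s^*\otimes K)$ converges to
the kernel $E$ of the obstruction map.

We have $E=\bigoplus_{\alpha>0}E_\alpha$, where
$E_\alpha=H_\alpha\oplus H_{-\alpha}$ if $\alpha$ is not simple. If
$\alpha$ is simple, $E_\alpha$ is a hyperplane in this sum which projects
onto both summands. The $E_\alpha$ are mutually orthogonal, and on
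$E_\alpha$ the pairing is a non-zero multiple of
$\varphi_\alpha\psi_{-\alpha}+\varphi_{-\alpha}\psi_\alpha$. Let
$\varphi\in E_\alpha$ lie in the kernel. Taking $\psi=\varphi$, we see
that one component vanishes, say $\varphi_{-\alpha}$. Taking $\psi$ with
$\psi_{-\alpha}\ne0$, we get $\varphi_\alpha=0$. So the kernel is zero on
$E$, and hence on $H^0(\V_s^*\otimes K)$ for small $s\ne0$.
\end{proof}

\begin{theorem}\label{th:zero}
Let $G$ be a compact connected Lie group, let $h=0$, and let $X$ be the
principal stratum of a component of $\M$. The action of $\Gamma$ on $X$ is
weakly mixing in each of the following cases.
\begin{enumerate}
\item[(a)] At least four of the classes $\Co_j$ are regular.
\item[(b)] The Lie algebra $\g$ is simple, the stabilizers on $X$ are
finite, and at least $5\dim G$ of the classes $\Co_j$ are non-central.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:reduce} we may assume that $X$ is irreducible.

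(a) Let $\Co_1,\ldots,\Co_4$ be regular. Each of them has a logarithm in
every open alcove. Take $\xi_1,\xi_2$ in the fundamental alcove, $\xi_3$
in its negative, and $\xi_j$ arbitrary for $j\ge5$. Take $\xi_4$ in the
alcove that contains $-\epsilon\xi_1-\sum_{j\ge5}\xi_j$ for small
$\epsilon>0$. The first three terms of \eqref{eq:ceil} add up to $2$ if
$\alpha>0$, and to $1$ if $\alpha<0$. The remaining terms add up to at
least $\lceil-\epsilon\langle\alpha,\xi_1\rangle\rceil$, which is $0$ or
$1$ respectively. Now apply Proposition \ref{prop:ceil} and Theorem
\ref{th:criterion}.

(b) Central classes can be absorbed into another class. So we assume that
all classes are non-central and $r\ge5d$, where $d=\dim G$. Call a block
of $d$ cyclically consecutive generators $c_j$ {\em good} if their common
centralizer is finite for almost all $\rho$. Some set of at most $d$
generators has finite centralizer. After a braid move, which may renumber
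the circles, there is therefore a good block.

By the submersion property of fusion in Section \ref{sec:fusion}, the
generators outside a good block are in general position in their classes.
Since $\g$ is simple, a general element of a non-central class does not
fix a given non-zero subspace pointwise. Hence every block disjoint from a
good block is good. As $r>2d$, all blocks are good.

Identify the representations of a four-holed sphere group with $G^3$. By
part (a) and Theorem \ref{th:criterion}, there is a dense Zariski open set
of triples $(y_1,y_2,y_3)$ with two properties: the pair $y_2,y_3$ has
finite centralizer, and every cocycle killed by all $df_\gamma$, including
those of the boundary curves, is a coboundary.

Let $y_1,y_2,y_3$ be the products of the last three disjoint blocks, and
let $j\le r-3d$. Both $(y_1,y_2,y_3)$ and $(c_jy_1,y_2,y_3)$ generate
embedded four-holed spheres. Since $r\ge5d$, some good block is disjoint
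from the three blocks and from $c_j$. Moreover, the product of a good
block is a submersion almost everywhere. Hence, for almost all $\rho$,
both triples lie in the open set above.

Now let $u\in\D_x^\om$, and represent it by a cocycle vanishing on
$y_1,y_2,y_3$. On the second triple this cocycle is a coboundary that
vanishes on $y_2,y_3$, hence it is zero. So it vanishes on all $c_j$ with
$j\le r-3d$. By cyclic symmetry, for any $r-3d$ consecutive generators,
$u$ has a representative vanishing on them. Two successive such sets share
a good block, so these representatives coincide. Thus $u=0$, which is
condition (b) of Theorem \ref{th:criterion}.
\end{proof}

\appendix
\section{The Hodge filtration}
We prove Lemma \ref{lem:hodge}. For closed surfaces, part (b) expresses
the holomorphy of the symbol in \cite{hi}.

Let $[\rho]\in X_\C$. The local monodromies of $\g_\rho$ are semisimple
with eigenvalues of modulus one. So flat frames define a norm near each
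puncture, up to equivalence. Let $\V$ be the vector bundle on $\bar\Sig$
whose sections are the bounded holomorphic sections of $\g_\rho$. In a
local coordinate $w$ it has a frame $w^\theta v$, with $v$ flat and
$0\le\theta<1$. The square-integrable holomorphic $1$-forms are the
sections of $\V^*\otimes K$. They are $O(|w|^{\epsilon-1})$ for some
$\epsilon>0$. Closed forms with this growth have local primitives that are
$O(|w|^\epsilon)$, and so $\om$ is given on them by the integral of the
wedge product.

The covariant derivative $\V\to\V^*\otimes K$ is a surjection of sheaves.
Its kernel is the direct image of the local system, whose first cohomology
is $\Hp$. If $\rho$ is $G$-valued, a global section of $\V$ has bounded
subharmonic norm. It is then parallel, hence zero. By semicontinuity
$H^0(\V)=0$ near $(x_0,z_0)$, and we obtain the exact sequence
\begin{equation}\label{eq:seq}
0\to H^0(\V^*\otimes K)\to T_xX_\C\to H^1(\V)\to0 .
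\end{equation}
The bundles $\V$ vary holomorphically with $(x,z)$, so $L$ is a
holomorphic subbundle. It is isotropic because the wedge product of two
$(1,0)$-forms vanishes, and it has half the dimension by Serre duality.

For (a), take $\mu$ with compact support. A form of type $(1,0)$ for the
Beltrami differential $t\mu$ is a multiple of $dw+t\mu\,d\bar w$. Hence
the $(0,1)$-part of $\p_\mu\varphi$ is $\mu\varphi$, and only this part
contributes to $\om(\p_\mu\varphi,\psi)$.

For (b), let $\nabla$ be the flat connection of $\rho$ and
$\psi\in H^0(\V^*\otimes K)$. Then $\nabla+\psi$ is flat. Near a puncture,
$\psi$ is integrable along rays, so the equation $\nabla g=-\psi g$ has a
unique holomorphic solution $g$ tending to $e$. Thus $\nabla+\psi$ has the
same boundary classes and the same bundle $\V$ as $\nabla$. The map
$\psi\mapsto[\nabla+\psi]$ therefore parametrizes an integral manifold of
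$L_{\cdot,z}$ by an open subset of a vector space. This proves
integrability and defines the affine structure.

Fix $\varphi\in H^0(\V^*\otimes K)$. Represent a curve through $[\nabla]$
by flat connections $\nabla+A_t$, with $A_t$ compactly supported, and
extend $\psi$ to a section $\psi_t$ of $L_{\cdot,z}$ along it. The curves
$[\nabla+A_t]$ and $[\nabla+A_t+\psi_t]$ have the same image in the leaf
space. Their velocities $\dot A$ and $\dot A+\dot\psi$ have the same
pairing with $\varphi$, because $\dot\psi$ has type $(1,0)$. So, along the
leaf, $\om(\varphi,\cdot)$ is the pull-back of a single covector on the
leaf space. By dimension, all covectors arise in this way.

Consequently, if $q$ is constant on the leaves and
$dq=\om(\varphi,\cdot)$, then $\varphi$ is constant on each leaf as an
element of $H^0(\V^*\otimes K)$. By (a), the derivative of $\p_\mu q$ in
the direction $\psi$ is a constant multiple of
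$\int\mu\,(\varphi\cdot\psi)$, which is constant on the leaf. Hence
$\p_\mu q$ is affine. \qed

\end{document}
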